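\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\defn[1]{\textsl{#1}}
\newcommand\cx{{\mathbb C}}
\newcommand\re{{\mathbb R}}
\newcommand\rats{{\mathbb Q}}
\newcommand\ints{{\mathbb Z}}
\newcommand\ff{{\mathbb F}}
\newcommand\circl{{\mathbb T}}
\newcommand\Ex{{\mathbb E}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\gras[2]{\mathcal{G}_{#1,#2}}
\newcommand\ip[2]{\left\langle#1,#2\right\rangle}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title{Quantum colourings from Grassmannian codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the chromatic number of a graph is not bounded by any function of its quantum chromatic number. More strongly, for every $\delta>0$ there is a graph of quantum chromatic number $3$ in which no independent set contains more than a $\delta$ fraction of the vertices. The graph may even be given a quantum homomorphism to any prescribed odd cycle. It is built from the Grassmannian codes of the binary Pauli group, which we control by averaging a nonnegative polynomial in the projection matrices over the code. We also show that Borsuk graphs of every dimension have quantum $4$-colourings, which gives graphs on $N$ vertices with quantum chromatic number at most $4$ and chromatic number at least $c\log N/\log\log N$.
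\end{abstract}

\section{Introduction}

In this paper, we use codes in complex Grassmannians to settle whether entanglement can save an unbounded number of colours in graph colouring.

A \defn{measurement} on $\cx^D$ with outcomes in a set $Y$ is a family $E=(E(y))_{y\in Y}$ of mutually orthogonal projection matrices that sum to $I$. All but finitely many of them are zero. A \defn{quantum homomorphism} from a graph $G$ to a graph $H$ assigns to each vertex $u$ of $G$ a measurement $E_u$ on a common space $\cx^D$, with outcomes in $V(H)$, so that
\[
E_u(h)E_v(h')=0 \quad\text{whenever $u\sim v$ and $h\not\sim h'$}.
\]
The \defn{quantum chromatic number} $\chi_q(G)$ is the least $k$ for which $G$ has a quantum homomorphism to $K_k$ \cite{cmnsw,mr}. It is the number of colours with which two separated players who share an entangled state can always convince a referee that they have coloured $G$. Taking $D=1$ recovers the chromatic number $\chi(G)$.

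The Hadamard graphs show that $\chi$ can be exponential in $\chi_q$ \cite{bct,ahks}. Cameron, Montanaro, Newman, Severini and Winter \cite{cmnsw} proved that the gap is at most exponential if the projections have rank one. More recently, Banakh, Ciardo, Kozik and Tu{\l}owiecki \cite{bckt} bounded $\chi$ in terms of the number of quantum colours together with $D$. These results leave open whether $\chi$ is bounded in terms of $\chi_q$ alone. The closest earlier result we know is due to Ciardo \cite{cia}: assuming a quantum version of Khot's $d$-to-$1$ conjecture, there are graphs with $\chi_q=3$ and $\chi$ arbitrarily large. We prove this with no assumption, and go beyond it in two directions. Theorem \ref{thm:three} makes every independent set small, so that even the fractional chromatic number is unbounded. Theorem \ref{thm:four} uses one more colour and gives explicit graphs with an almost logarithmic gap. Table \ref{tab:gaps} compares these results.

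\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\begin{center}
\begin{tabular}{|l||c|c|}
\hline
 & $\chi_q$ & classical behaviour \\
\hline
Hadamard graphs & $O(\log N)$ & $\chi\geq N^{c}$ \\
Ciardo (conditional) & $3$ & $\chi\to\infty$ \\
\hline
Theorem \ref{thm:three} & $3$ & $\alpha/N\to0$ \\
Theorem \ref{thm:four} & $\leq 4$ & $\chi\geq c\log N/\log\log N$ \\
\hline
\end{tabular}
\caption{Gaps for graphs with $N$ vertices and independence number $\alpha$.}
\label{tab:gaps}
\end{center}
\end{table}

Roy \cite{roy} extended Delsarte theory to the Grassmannian $\gras{m}{D}$ of $m$-dimensional subspaces of $\cx^D$. There a subspace $a$ is represented by its projection matrix $P_a$, and a finite code is constrained by averaging over it a low-degree polynomial in $P_a$ whose sign is known. Among Roy's examples are the codes formed by the eigenspaces of Abelian subgroups of a Pauli group, a complex version of a construction of Calderbank, Hardin, Rains, Shor and Sloane \cite{chrss}. We prove a fourth-moment bound for the binary form of those codes. The outcome is a strong quantitative form of the Kochen--Specker phenomenon: eigenspaces cannot be chosen consistently, even a small fraction of the time.

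The scheme that turns such a statement into a bound on independent sets is not ours. Its ingredients are circle-valued vertices on a chain of layers, Austin's junta theorem, an alignment lemma for lists, and geometrically distributed amplitudes. We recall it from a preprint of OpenAI \cite{oai} on the NP-hardness of finding large independent sets in $3$-colourable graphs. That preprint is cited from memory, and we assume no result from it. What we add is a metric that allows the scheme to work with noncommuting measurements, the bound for Pauli codes, and the separate topological argument for four colours.

The paper is arranged as follows. Section \ref{sec:meas} defines the metric on measurements, and Section \ref{sec:pauli} describes the codes. In Section \ref{sec:bounds} we prove the bounds for these codes. Sections \ref{sec:infl} and \ref{sec:lists} contain the facts we need about Lipschitz functions and about families of lists. These are combined in Section \ref{sec:three} to give the result for three colours. Section \ref{sec:four}, which depends only on Sections \ref{sec:meas} and \ref{sec:pauli}, treats four colours.

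\section{Measurements}
\label{sec:meas}

In this section we make the measurements with outcomes in a metric space into a metric space themselves.

Let $Y$ be a metric space with an isometric involution, written $y\mapsto -y$. A map between two such spaces is \defn{odd} if it commutes with the involutions. Products always carry the maximum metric. Let $\cQ_D(Y)$ be the set of measurements on $\cx^D$ with outcomes in $Y$, and define
\[
\rho(E,F):=\max\{\dist(y,y') : E(y)F(y')\neq0\},\qquad (-E)(y):=E(-y).
\]

\begin{lemma}
The function $\rho$ is a metric on $\cQ_D(Y)$, and $E\mapsto -E$ is an isometry.
\end{lemma}

\begin{proof}
Symmetry follows by taking adjoints. If $\rho(E,F)=0$, then $E(y)=E(y)F(y)=F(y)$ for all $y$. For the triangle inequality, write
\[
E(y)E''(y'')=\sum_{y'}E(y)E'(y')E''(y'').
\]
If the left side is nonzero, then for some $y'$ both $E(y)E'(y')$ and $E'(y')E''(y'')$ are nonzero. The last claim is clear.
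\end{proof}

The measurements being compared need not commute, but a small distance still forces exact orthogonality. This is what a quantum colouring requires.

\begin{lemma}
\label{lem:colour}
Suppose $c:Y\to V(H)$ sends $y$ and $y'$ to adjacent vertices whenever $\dist(y,-y')\leq\eta$. Suppose the vertices $u$ of $G$ carry measurements $E_u\in\cQ_D(Y)$ with $\rho(E_u,-E_v)\leq\eta$ whenever $u\sim v$. Then $G$ has a quantum homomorphism to $H$.
\end{lemma}

\begin{proof}
Assign to $u$ the measurement $h\mapsto\sum_{c(y)=h}E_u(y)$. If $u\sim v$ and $E_u(y)E_v(y')\neq0$, then $\dist(y,-y')\leq\eta$, so $c(y)\sim c(y')$.
\end{proof}

Maps into these spaces can be composed in the same way as quantum homomorphisms \cite{mr}.

\begin{lemma}
\label{lem:compose}
Let $\phi:X\to\cQ_D(Y)$ and $\psi:Y\to\cQ_{D'}(Z)$ be odd, with Lipschitz constants $C$ and $C'$. Then there is an odd $CC'$-Lipschitz map $X\to\cQ_{DD'}(Z)$.
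\end{lemma}

\begin{proof}
Put $\omega(x)(z):=\sum_y\phi(x)(y)\otimes\psi(y)(z)$. Each $\omega(x)$ is a measurement, and $\omega$ is odd. If $\omega(x)(z)\,\omega(x')(z')\neq0$, then there are $y$ and $y'$ with $\phi(x)(y)\phi(x')(y')\neq0$ and $\psi(y)(z)\psi(y')(z')\neq0$. Hence $\dist(z,z')\leq C'\dist(y,y')\leq CC'\dist(x,x')$.
\end{proof}

\section{Pauli codes}
\label{sec:pauli}

We now describe the binary version of the codes in \cite[Section 8]{roy}.

Let $V:=\ff_2^{2n}$, with its standard symplectic form $[u,v]$. The Pauli matrices $W(v)$, for $v\in V$, are the $n$-fold tensor products of $I$ and the three Hermitian Pauli matrices of order $2$. They are Hermitian, they square to $I$, and
\[
W(u)W(v)=(-1)^{[u,v]}W(v)W(u).
\]
The product $W(u)W(v)$ is a scalar multiple of $W(u+v)$, and the scalar is $\pm1$ when $[u,v]=0$. Writing $\tau$ for the trace normalized by $\tau(I)=1$, we have $\tau(W(v))=0$ for $v\neq0$.

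Let $L\leq V$ be totally isotropic of dimension $\ell$. The matrices $W(v)$ with $v\in L$ have $2^\ell$ common eigenspaces, each of dimension $2^{n-\ell}$, and we denote the set of these by $M(L)$. For $a\in M(L)$, let $\chi_a(v)=\pm1$ be the eigenvalue of $W(v)$ on $a$. Then
\begin{equation}
\label{eqn:proj}
P_a=2^{-\ell}\sum_{v\in L}\chi_a(v)W(v).
\end{equation}
The union of the sets $M(L)$ over all $L$ of dimension $\ell$ is a code in $\gras{2^{n-\ell}}{2^n}$.

If $L'\leq L$, then each $a\in M(L)$ lies in exactly one element of $M(L')$. For $b\in M(L')$, the product $\chi_a\chi_b$ is a character of $L'$, and it is trivial precisely when $a\subseteq b$.

A function $x:M(L)\to Y$ defines a measurement $[L,x]\in\cQ_{2^n}(Y)$, namely $y\mapsto\sum_{x(a)=y}P_a$. Two properties will be used repeatedly. First,
\begin{equation}
\label{eqn:sup}
\rho([L,x],[L,x'])=\max_a\dist(x(a),x'(a)).
\end{equation}
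Second, if $L'\leq L$ and $x$ factors through a function $x'$ on $M(L')$, then $[L,x]=[L',x']$.

\section{Bounds}
\label{sec:bounds}

In this section we show that a fixed linear function of $P_a$ with bounded coefficients is usually small on all of $M(L)$ at once. To do so, we average its fourth power over the code.

\begin{lemma}
\label{lem:moment}
Let $V'\leq V$ be a nondegenerate subspace, let $g:V'\to[-1,1]$, and put $H:=\sum_{v\in V'}g(v)W(v)$. If $L$ is a uniformly random totally isotropic subspace of $V'$ of dimension $\ell\geq3$, then
\[
\Ex\max_{a\in M(L)}|\tau(HP_a)|\leq3\cdot2^{-\ell/8}.
\]
\end{lemma}

\begin{proof}
Let $\dim V'=2k$, so $k\geq\ell$. By \eqref{eqn:proj}, $\tau(HP_a)=2^{-\ell}\sum_{v\in L}g(v)\chi_a(v)$. For $v_1,\ldots,v_4\in L$ we have $\sum_a\prod_i\chi_a(v_i)=2^\ell\tau(W(v_1)\cdots W(v_4))$, which vanishes unless $v_4=v_1+v_2+v_3$. With this value of $v_4$, define
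\[
p(v_1,v_2,v_3):=g(v_1)g(v_2)g(v_3)g(v_4)\,\tau(W(v_1)W(v_2)W(v_3)W(v_4)).
\]
Then $|p|\leq1$, and $\sum_a\tau(HP_a)^4$ is the average of $p$ over $L^3$. A random triple in $L^3$ is linearly dependent with probability at most $7\cdot2^{-\ell}$. If $L$ is also random and the triple is independent, then by Witt's theorem it is uniform among the independent, pairwise orthogonal triples in $V'$.

We first sum $p$ over all pairwise orthogonal triples in $V'$. For $w\in V'$, let $H_w$ be the part of the sum defining $H$ in which $[v,w]=0$. Anticommuting pairs cancel in $H_w^2$, so the sum we want is
\[
\sum_{w\in V'}g(w)\,\tau\big(H_w^2\,W(w)H\big).
\]
The matrices $W(v)$ with $v\in V'$ span a $*$-algebra of dimension $4^k$ with trivial centre, which is therefore a full matrix algebra of order $2^k$. Hence $\|H\|^2\leq2^k\tau(H^2)\leq2^{3k}$. Since $H_w^2$ is positive semidefinite and $\tau(H_w^2)\leq4^k$, the sum is at most $4^k\cdot4^k\cdot2^{3k/2}=2^{11k/2}$ in absolute value.

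At most $7\cdot2^{4k}$ triples are dependent, and the number of independent orthogonal triples is
\[
(2^{2k}-1)(2^{2k-1}-2)(2^{2k-2}-4)\geq2^{6k}/16.
\]
So the average of $p$ over the latter is at most $32\cdot2^{-k/2}$ in absolute value. Altogether,
\[
\Ex\sum_{a\in M(L)}\tau(HP_a)^4\leq32\cdot2^{-k/2}+7\cdot2^{-\ell}\leq81\cdot2^{-\ell/2}.
\]
Every term on the left is nonnegative, so the result follows from Jensen's inequality.
\end{proof}

For integers $r,s\geq2$, take $n=rs$. By a \defn{random flag} we mean a uniformly random chain $L_1>L_2>\cdots>L_r$ of totally isotropic subspaces of $V$ with $\dim L_j=(r+1-j)s$. The next result says that the top and bottom of a flag cannot agree on an eigenspace.

\begin{theorem}
\label{thm:agree}
Let $1\leq i<r$. Suppose $a\in M(L_i)$ is chosen as a function of $L_1,\ldots,L_i$, and $b\in M(L_r)$ is chosen as a function of $L_{i+1},\ldots,L_r$. Then for a random flag,
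\[
\Pr(a\subseteq b)\leq7\cdot2^{-s/8}.
\]
\end{theorem}

\begin{proof}
Let $k:=\dim L_{i+1}$. Given $L_1,\ldots,L_i$, generate the rest of the flag from a uniformly random independent sequence $v_1,\ldots,v_k$ in $L_i$, letting each later $L_j$ be the span of an initial segment. Given the flag, $v_1$ is uniform in $L_r\setminus\{0\}$. The indicator of $a\subseteq b$ is the average of $\chi_a\chi_b$ over $L_r$, so
\[
\Pr(a\subseteq b)\leq2^{-s}+|\Ex\,\chi_a(v_1)\chi_b(v_1)|.
\]

Condition on $v_2,\ldots,v_k$, so that $b$ is a function of $v_1$ alone. Let $L^*$ be their span, and fix a complement $V'$ of $L^*$ in $(L^*)^\perp$; it is nondegenerate. Then $L_i=L^*\oplus L'$, where $L'$ is a uniformly random totally isotropic subspace of $V'$ of dimension $s+1$. Given $L_1,\ldots,L_i$, we have $v_1=w+v$ with $w$ uniform in $L^*$ and $v$ independently uniform in $L'\setminus\{0\}$.

Condition on $w$ as well. For nonzero $v\in V'$, write $W(w+v)=\epsilon(v)W(w)W(v)$ with $\epsilon(v)=\pm1$. Put $g(v):=\epsilon(v)\chi_b(w+v)$, where $b$ is the choice made when $v_1=w+v$, and put $g(0):=0$. This function does not depend on $L'$, and
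\[
\chi_a(v_1)\chi_b(v_1)=\chi_a(w)\,g(v)\chi_a(v).
\]
Define $H$ from $g$ as in Lemma \ref{lem:moment}. The average of the right side over $v\in L'\setminus\{0\}$ has absolute value at most $2\max_{a'\in M(L')}|\tau(HP_{a'})|$. By that lemma, its expectation is at most $6\cdot2^{-s/8}$ in absolute value.
\end{proof}

Characteristic two is essential here. In odd characteristic, the Pauli matrices can be normalized so that $W(u)W(v)=W(u+v)$ for all orthogonal $u$ and $v$ (see \cite{gro}). Their common fixed spaces then form a perfectly consistent choice.

\section{Influences}
\label{sec:infl}

This section records two facts about functions that are Lipschitz for the maximum metric. Norms are taken with respect to Lebesgue measure, and $\Ex_SF$ denotes the conditional expectation of $F$ given the coordinates in $S$. The first fact is due to Austin \cite{aus}. It is stated there for the $L^1$ norm, which is equivalent for bounded functions.

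\begin{theorem}
\label{thm:austin}
For all $\Lambda,\epsilon>0$ there is a positive integer $d(\Lambda,\epsilon)$ with the following property. If $M$ is a finite set and $F:[0,1]^M\to[-1,1]$ is $\Lambda$-Lipschitz, then $\|F-\Ex_SF\|_2^2\leq\epsilon$ for some $S\subseteq M$ of size at most $d(\Lambda,\epsilon)$.
\end{theorem}

Let $\circl:=\re/\ints$ be the circle, with the involution $y\mapsto y+\frac12$. Thus a real function $\Phi$ on $\circl^M$ is odd if adding $\frac12$ to every coordinate changes its sign. For $c\in M$, define the \defn{weight}
\[
w_c(\Phi):=\|\Phi-\Ex_{M\setminus\{c\}}\Phi\|_2.
\]
This is a seminorm, and $w_c(\Phi)\leq\|\Phi\|_2$.

\begin{lemma}
\label{lem:weights}
For all $\Lambda,\delta>0$ there is a $\kappa>0$ such that every odd $\Lambda$-Lipschitz function $\Phi:\circl^M\to[-1,1]$ satisfies the following:
\begin{itemize}
\item[(a)] $\sum_cw_c(\Phi)^2\leq\Lambda^2$;
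\item[(b)] if $\|\Phi\|_2^2\geq\delta$, then $w_c(\Phi)\geq\kappa$ for some $c$.
\end{itemize}
\end{lemma}

\begin{proof}
The Lipschitz condition gives $\sum_c|\partial_c\Phi|\leq\Lambda$ almost everywhere, and the Poincar\'e inequality on the circle gives $w_c(\Phi)\leq\|\partial_c\Phi\|_2$. This proves (a).

For (b), take $S$ from Theorem \ref{thm:austin} with $\epsilon=\delta/2$, so that $\|\Ex_S\Phi\|_2^2\geq\delta/2$. An odd function has mean zero, so every frequency in the Fourier series of $\Ex_S\Phi$ involves some coordinate in $S$. Hence $\|\Ex_S\Phi\|_2^2\leq\sum_{c\in S}w_c(\Phi)^2$, and we may take $\kappa^2=\delta/(2d(\Lambda,\delta/2))$.
\end{proof}

\section{Lists}
\label{sec:lists}

In this section we prove the alignment lemma mentioned in the introduction.

Write $J<J'$ if every element of $J$ precedes every element of $J'$. Given $K$ and $d$, a \defn{list system} on $[r]=\{1,\ldots,r\}$ assigns a set $A_J$ of size at most $d$ to each nonempty $J\subseteq[r]$ of size at most $K$. The system is \defn{separated} if $A_J\cap A_{J'}=\emptyset$ whenever $J<J'$. A $K$-subset $B$ of $[r]$ is \defn{aligned} if each $c\in\bigcup_{J\subseteq B}A_J$ has an index $j(c)$ that belongs to every $J\subseteq B$ with $c\in A_J$.

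We use Pestov's form of Ramsey's theorem \cite{pes}. Let $\Gamma$ be the group of order-preserving bijections of $\rats$, with the topology of pointwise convergence on the discrete set $\rats$. Then every continuous action of $\Gamma$ on a nonempty compact Hausdorff space has a fixed point. The Hilbert space argument in the following proof is of a kind familiar from the theory of exchangeability; compare \cite{jt}.

\begin{lemma}
\label{lem:align}
For all $K,d\geq2$ and $\delta>0$, there are an integer $r\geq K$ and a probability distribution $\nu$ on the $K$-subsets of $[r]$ such that, for every separated list system, a set drawn from $\nu$ is aligned with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
Suppose not. There are finitely many list systems on $[r]$ up to renaming the entries. So by the minimax theorem, for each $r\geq K$ there is a random separated system in which every $K$-subset fails to be aligned with probability more than $\delta$. Transfer it, preserving order, to the first $r$ terms of an enumeration of $\rats$.

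Let $\Omega$ be the locally compact space of nonzero $\{0,1\}$-vectors $(\omega_J)$ indexed by the nonempty subsets of $\rats$ of size at most $K$. It is covered by the compact open sets $\Omega_J:=\{\omega_J=1\}$. For a $K$-subset $B$, let $N_B$ be the set of $\omega$ for which the family $\{J\subseteq B:\omega_J=1\}$ is nonempty and has empty intersection. This set is also compact and open. Consider the Radon measures $\lambda$ on $\Omega$ such that
\begin{equation}
\label{eqn:lambda}
\lambda(\Omega_J)\leq d,\qquad\lambda(\Omega_J\cap\Omega_{J'})=0\ \text{ if } J<J',\qquad\lambda(N_B)\geq\delta,
\end{equation}
for all $J$, $J'$ and $B$.

Each entry $c$ of a list system gives a point of $\Omega$, which records the lists containing $c$. The expected counting measure of these points, for the $r$-th random system, satisfies the first two conditions. It satisfies the third for any given $B$ once $r$ is large. A vague limit point therefore satisfies all three. The solutions of \eqref{eqn:lambda} form a vaguely compact set on which $\Gamma$ acts continuously, so by Pestov's theorem there is a $\Gamma$-invariant solution $\lambda$.

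For finite $S\subset\rats$, let $\Gamma_S$ be the pointwise stabilizer of $S$, and let $\mathcal{H}_S$ be the set of nonnegative $\Gamma_S$-invariant functions in $L^2(\lambda)$. We claim that if $g\in\mathcal{H}_S$ and $h\in\mathcal{H}_T$, then some function in $\mathcal{H}_{S\cap T}$ is positive almost everywhere on $\{g>0,\,h>0\}$. It suffices to take $j\in S\setminus T$ and find such a function in $\mathcal{H}_{S'}$, where $S':=S\setminus\{j\}$, since this step can be repeated.

For $q$ in the interval of $\rats\setminus S'$ containing $j$, let $g_q$ be the image of $g$ under any element of $\Gamma_{S'}$ that takes $j$ to $q$. This is well defined. The group $\Gamma_{S'}$ is transitive on increasing pairs from the interval, so $\ip{g_q}{g_{q'}}$ has the same value for all $q\neq q'$. Consequently the averages of $g_q$ over any two sets, of sizes $p$ and $p'$, have squared distance at most $\|g\|_2^2(1/p+1/p')$. As the size grows, these averages converge to a single limit $\bar g$, and $\bar g\in\mathcal{H}_{S'}$.

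Let $h'$ agree with $h$ where $\bar g=0$ and vanish elsewhere. Then $h'$ is invariant under $\Gamma_{S'\cup T}$. Since $j\notin S'\cup T$, we get $\ip{g_q}{h'}=\ip{g}{h'}$ for all $q$ sufficiently near $j$. Averaging over such $q$ gives $\ip{g}{h'}=\ip{\bar g}{h'}=0$. So $\bar g>0$ almost everywhere on $\{g>0,\,h>0\}$, which proves the claim.

Now suppose $J_1,\ldots,J_p$ have empty intersection. The indicator of $\Omega_{J_i}$ lies in $\mathcal{H}_{J_i}$, so by the claim some $h\in\mathcal{H}_\emptyset$ is positive almost everywhere on $\bigcap_i\Omega_{J_i}$. By \eqref{eqn:lambda}, the set $\Omega_{J_1}$ has infinitely many translates under $\Gamma$ that are pairwise disjoint up to null sets. The integral of $h^2$ is the same on each, so it is zero. Thus $\bigcap_i\Omega_{J_i}$ is null. But $N_B$ is a finite union of such sets, contradicting $\lambda(N_B)\geq\delta$.
\end{proof}

\section{Three colours}
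\label{sec:three}

We first construct a finite set of circle-valued measurements on which every odd Lipschitz function is small on average. The graphs follow quickly from this.

\begin{theorem}
\label{thm:conc}
For all $\Lambda\geq1$ and $0<\delta<1$, there are an integer $D$ and a finitely supported probability measure $\mu$ on $\cQ_D(\circl)$ such that
\[
\int f^2\,d\mu\leq7\delta
\]
for every odd $\Lambda$-Lipschitz function $f:\cQ_D(\circl)\to[-1,1]$.
\end{theorem}

\begin{proof}
We choose the parameters in the following order.
\begin{itemize}
\item Take $\kappa$ from Lemma \ref{lem:weights}, and integers $m\geq2\Lambda/\kappa$ and $R\geq4\Lambda^2/(\kappa^2\delta)$.
\item A \defn{random amplitude} takes the value $i/m$, for $0\leq i\leq m$, with probability proportional to $R^{-i}$. Take $K\geq2$ so large that among $K$ independent amplitudes, some amplitude equals $1$ with probability at least $1-\delta$.
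\item Put $d:=m^Kd(K\Lambda,\delta\kappa^2)$, and take $r$ and $\nu$ from Lemma \ref{lem:align}.
\item Take $s\geq2$ with $4^rd^2\cdot7\cdot2^{-s/8}\leq\delta$, and put $D:=2^{rs}$.
\end{itemize}

Given a flag, write $M_j:=M(L_j)$, and for $a\in M_1$ let $a_j$ be the element of $M_j$ containing $a$. For $t\in\{0,\frac1m,\ldots,1\}^r$ and $\theta=(\theta_1,\ldots,\theta_r)$ with $\theta_j\in[0,1]^{M_j}$, define $x_{t,\theta}:M_1\to\circl$ by
\[
x_{t,\theta}(a):=\sum_{j=1}^rt_j\,\theta_j(a_j).
\]
Choose a random flag and a uniform $\theta$. Independently, draw $B$ from $\nu$, let the $t_j$ with $j\in B$ be independent random amplitudes, and let the other $t_j$ be zero. We will show that
\begin{equation}
\label{eqn:six}
\Ex\,f([L_1,x_{t,\theta}])^2\leq6\delta.
\end{equation}
Rounding the values of $x_{t,\theta}$ to a grid of mesh at most $\delta/(2\Lambda)$ changes $f^2$ by at most $\delta$, by \eqref{eqn:sup}. So the law of the rounded measurement, which does not depend on $f$, is the required $\mu$.

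\medskip
\noindent\textsl{The lists.} Suppose $t$ has support $J$, where $1\leq|J|\leq K$. Put
\[
F_t(\theta):=f([L_1,x_{t,\theta}]),
\]
regarded as a function of $(\theta_j)_{j\in J}$. It is $K\Lambda$-Lipschitz. Since $x_{t,\theta}$ factors through $M_{\min J}$, the function $F_t$ depends on the flag only through $(L_j)_{j\in J}$. By Theorem \ref{thm:austin} there is a set $S_t\subseteq\bigcup_{j\in J}M_j$ of at most $d(K\Lambda,\delta\kappa^2)$ coordinates such that
\begin{equation}
\label{eqn:junta}
\|F_t-\Ex_{S_t}F_t\|_2^2\leq\delta\kappa^2.
\end{equation}
We choose $S_t$ as a function of $t$ and $(L_j)_{j\in J}$. Let $A_J$ consist of the elements of $M_r$ that contain a member of $S_t$ for some $t$ with support $J$. Then $|A_J|\leq d$.

Suppose $J<J'$, and let $i:=\max J$. Each entry of $A_J$ is the element of $M_r$ containing one of at most $d$ elements of $M_i$, and these are determined by $L_1,\ldots,L_i$. The entries of $A_{J'}$ are determined by $L_{i+1},\ldots,L_r$. By Theorem \ref{thm:agree}, the two lists meet with probability at most $7d^2\,2^{-s/8}$. So the system is separated with probability at least $1-\delta$. Since $B$ is independent of the flag, $B$ is aligned with probability at least $1-2\delta$.

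From now on, fix a flag and an aligned set $B$, with indices $j(c)$. It remains to show that $\Ex_{t,\theta}F_t(\theta)^2\leq4\delta$.

\medskip
\noindent\textsl{Heavy coordinates lie in the lists.} For every $t$ and $\theta$, define a function on $\circl^{M_r}$ by
\[
\Phi_{t,\theta}(z):=f\big([L_1,\;a\mapsto x_{t,\theta}(a)+z(a_r)]\big).
\]
It is odd and $\Lambda$-Lipschitz. Call $t$ \defn{full} if $t_j=1$ for some $j$. Fix a full $t$, with support $J$, and fix such an index $j$. Define $\theta^z$ from $\theta$ by adding $z(c)$, modulo $1$, to $\theta_j(b)$ whenever $b\in M_j$ is contained in $c\in M_r$. Then $\Phi_{t,\theta}(z)=F_t(\theta^z)$, and for each $z$ the map $\theta\mapsto\theta^z$ preserves measure. Hence
\[
\Ex_\theta\|\Phi_{t,\theta}\|_2^2=\Ex_\theta F_t(\theta)^2.
\]

The function $\Psi_{t,\theta}(z):=(\Ex_{S_t}F_t)(\theta^z)$ depends only on the coordinates $z(c)$ with $c\in A_J$. Therefore
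\[
w_c(\Phi_{t,\theta})\leq\|\Phi_{t,\theta}-\Psi_{t,\theta}\|_2\qquad(c\notin A_J).
\]
By \eqref{eqn:junta} and Markov's inequality, the right side is less than $\kappa$ except on a set of $\theta$ of measure at most $\delta$. Let $h(t,\theta)$ be the number of $c\in A_J$ with $w_c(\Phi_{t,\theta})\geq\kappa$. Outside the exceptional set, Lemma \ref{lem:weights}(b) shows that either $\|\Phi_{t,\theta}\|_2^2<\delta$ or $h(t,\theta)\geq1$. So for every full $t$,
\begin{equation}
\label{eqn:heavy}
\Ex_\theta F_t(\theta)^2\leq2\delta+\Ex_\theta\,h(t,\theta).
\end{equation}

\medskip
\noindent\textsl{Heavy coordinates are rare.} Fix $\theta$, and consider a pair $(t,c)$ counted by $h(t,\theta)$, with $t$ full and supported in $B$. Because $B$ is aligned, $t_{j(c)}>0$. Let $t'$ be obtained from $t$ by lowering this amplitude by $1/m$. The map $(t,c)\mapsto(t',c)$ is injective, and $\Pr(t')=R\Pr(t)$. By \eqref{eqn:sup}, the functions $\Phi_{t,\theta}$ and $\Phi_{t',\theta}$ differ everywhere by at most $\Lambda/m\leq\kappa/2$, so $w_c(\Phi_{t',\theta})\geq\kappa/2$. For any given $t'$, Lemma \ref{lem:weights}(a) allows at most $4\Lambda^2/\kappa^2$ such coordinates $c$. It follows that
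\[
\sum_{t\text{ full}}\Pr(t)\,h(t,\theta)\leq\frac1R\sum_{t'}\Pr(t')\,\frac{4\Lambda^2}{\kappa^2}\leq\delta.
\]
Now average \eqref{eqn:heavy} over the full $t$. The remaining $t$ have total probability at most $\delta$, so $\Ex_{t,\theta}F_t(\theta)^2\leq4\delta$. This proves \eqref{eqn:six}.
\end{proof}

\begin{theorem}
\label{thm:three}
For every $k\geq1$ and $\epsilon>0$, there is a finite graph $G$ with a quantum homomorphism to the cycle $C_{2k+1}$ and with
\[
\alpha(G)\leq\epsilon\,|V(G)|.
\]
If $\epsilon<1/2$, then $\chi_q(G)=3$, while $\chi(G)\geq1/\epsilon$.
\end{theorem}

\begin{proof}
We may assume $\epsilon<1$. Let $\eta:=1/(4k+2)$, and apply Theorem \ref{thm:conc} with $\Lambda=2/\eta$ and $\delta=\epsilon/8$. Choose a finite family of measurements $E_u$, with repetitions allowed, whose uniform distribution is within $\delta$ of $\mu$ in total variation. Let $G$ have the indices $u$ as its vertices, with
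\[
u\sim v\iff\rho(E_u,-E_v)\leq\eta.
\]
There are no loops, since $\rho(E,-E)=1/2$ for every $E$.

Regard $C_{2k+1}$ as the graph on $\ints_{2k+1}$ in which adjacent vertices differ by $k$ or $k+1$. Put $c(y):=\lfloor(2k+1)y\rfloor$. If $y'$ is within $\eta$ of $y+\frac12$, then $(2k+1)(y'-y)$ lies in $[k,k+1]$ modulo $2k+1$, so $c(y)\sim c(y')$. Lemma \ref{lem:colour} now gives the quantum homomorphism.

Next, take a nonempty independent set, and let $A$ be the set of its measurements. Then $\rho(E,-F)>\eta$ for all $E,F\in A$. Define
\[
\phi(E):=\max\{0,\,1-\rho(E,A)/\eta\},\qquad f(E):=\phi(E)-\phi(-E).
\]
The function $f$ is odd and $\Lambda$-Lipschitz, takes values in $[-1,1]$, and equals $1$ on $A$. Hence $\mu(A)\leq7\delta$, and the independent set contains at most $8\delta|V(G)|$ vertices.

Finally, odd cycles are $3$-colourable, so $\chi_q(G)\leq3$. A graph with $\chi_q\leq2$ is bipartite \cite{cmnsw}, which is impossible when $\epsilon<1/2$.
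\end{proof}

As an illustration, the theorem has a consequence that mentions only subspaces.

\begin{corollary}
For every $k\geq1$ and $\epsilon>0$, there are an integer $D$ and a finite family in $\gras{kD}{(2k+1)D}$, with repetitions allowed, such that every subfamily of relative size greater than $\epsilon$ contains two orthogonal subspaces.
\end{corollary}

\begin{proof}
Let $(E_u)$ be the quantum homomorphism of Theorem \ref{thm:three}, acting on $\cx^D$. Let $I_0,\ldots,I_{2k}$ be the rotations of an independent set of size $k$ in $C_{2k+1}$, and put
\[
P_u:=\bigoplus_{i=0}^{2k}\;\sum_{h\in I_i}E_u(h).
\]
Each $h$ lies in $k$ of the sets $I_i$, so $P_u$ is a projection of rank $kD$. If $u\sim v$, then $P_uP_v=0$.
\end{proof}

Thus the subspaces can have any dimension ratio $k/(2k+1)$, arbitrarily close to $1/2$. The ratio $1/2$ itself is impossible for $\epsilon<1/2$: a subspace is then orthogonal only to its complement, so at least half of any family is free of orthogonal pairs.

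\section{Four colours}
\label{sec:four}

The compactness argument in Lemma \ref{lem:align} gives no estimate for the size of the graphs above. In this section we obtain an explicit gap with one more colour, by showing that the Borsuk--Ulam theorem fails for measurements.

Let $|x|$ denote the maximum norm, and let $\Sigma_k:=\{x\in\re^k:|x|=1\}$. This is a sphere of dimension $k-1$, with negation as its involution. There is no odd continuous map from $\Sigma_4$ to $\Sigma_3$. However, we have the following.

\begin{lemma}
\label{lem:gadget}
There is an odd Lipschitz map $\Sigma_4\to\cQ_4(\Sigma_3)$.
\end{lemma}

\begin{proof}
We use the square of Mermin and Peres \cite{mer,per}:
\[
\begin{matrix}
\sigma_x\otimes I&I\otimes\sigma_x&\sigma_x\otimes\sigma_x\\
I\otimes\sigma_z&\sigma_z\otimes I&\sigma_z\otimes\sigma_z\\
\sigma_x\otimes\sigma_z&\sigma_z\otimes\sigma_x&\sigma_y\otimes\sigma_y.
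\end{matrix}
\]
Each row and column consists of the matrices $W(v)$ for the nonzero $v$ in a totally isotropic plane $L\leq\ff_2^4$. The product of the three matrices is $-I$ in the last column, and $I$ in the other five cases.

Write $Y:=\Sigma_3$, and identify $E\in\cQ_4(Y)$ with the triple of matrices $\big(\sum_yy_iE(y)\big)_{i=1}^3$. For each totally isotropic $L$, the set $X_L$ of all measurements $[L,x]$ is then a linearly embedded copy of $Y^{M(L)}$. Let $X$ be the union of the $X_L$ over the six planes, with the Euclidean topology. It is a compact polyhedron on which negation acts freely. Each $X_L$ is simply connected, and each intersection $X_L\cap X_{L'}=X_{L\cap L'}$ is connected and contains $X_{\{0\}}$. By van Kampen's theorem $X$ is simply connected, and so $\pi_2(X)=H_2(X)$ by the Hurewicz theorem.

Fix $y_0\in Y$. Suppose $P$ is a sum of projections $P_a$ with $a\in M(L)$, for one of the six planes $L$. Let $\langle P\rangle\in H_2(X)$ be the class of the map which sends $y\in Y$ to the measurement with outcome $y$ on $P$ and outcome $y_0$ on $I-P$. This definition does not involve $L$. In $H_2(X_L)\cong\ints^{M(L)}$, the same map represents the characteristic vector of the eigenspaces that make up $P$. Negation acts as $-1$ on $H_2(X_L)$, because the antipodal map of $Y$ has degree $-1$.

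For a matrix $A$ in the square, put $A^-:=(I-A)/2$. On a common eigenspace of a row or column $A_1,A_2,A_3$, the number of eigenvalues equal to $-1$ is even if the product is $I$, and odd if it is $-I$. Let $\mathcal{Z}$ be the subgroup of $H_2(X)$ generated by the classes $\langle P\rangle$. Modulo $2\mathcal{Z}$, the sum $\langle A_1^-\rangle+\langle A_2^-\rangle+\langle A_3^-\rangle$ is therefore $\langle I\rangle$ for the last column and $0$ otherwise. Add these six relations. Each matrix occurs twice, so
\[
\langle I\rangle+2\beta=0\quad\text{for some }\beta\in\mathcal{Z}.
\]

The inclusion of $Y$ as $X_{\{0\}}$ is an odd map of class $\langle I\rangle$. Alter it on a small disc by attaching a sphere of class $\beta$, and alter it on the antipodal disc so that it remains odd. The antipodal map reverses the orientation of $Y$, and negation sends $\beta$ to $-\beta$, so the second alteration also adds $\beta$. We obtain an odd map $Y\to X$ of class $\langle I\rangle+2\beta=0$. Regard $Y$ as the equator of $\Sigma_4$. Being null-homotopic, our map extends to one hemisphere, and then by oddness to the other.

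Triangulate $X$ symmetrically, with each $X_L$ a subcomplex, and triangulate $\Sigma_4$ symmetrically and finely. Choose a simplicial approximation of our map on one vertex from each antipodal pair, and extend it by oddness. The result is an odd map which sends each simplex affinely into some $X_L$. By \eqref{eqn:sup}, it is Lipschitz for $\rho$ on each simplex. Any two points of $\Sigma_4$ are joined in $\Sigma_4$ by a polygonal path whose length is at most a constant times their distance. So the map is Lipschitz for $\rho$ on all of $\Sigma_4$.
\end{proof}

\begin{corollary}
\label{cor:sphere}
There is an absolute constant $C$ such that for every $k\geq4$ there are an integer $D$ and an odd $k^C$-Lipschitz map $\Sigma_k\to\cQ_D(\Sigma_3)$.
\end{corollary}

\begin{proof}
Let $\phi$ be the map in Lemma \ref{lem:gadget}, with Lipschitz constant $C_0$. Extend it to a map $\re^4\to\cQ_4(\re^3)$ by multiplying the outcomes of $\phi(x/|x|)$ by $|x|$, and giving $\phi(0)$ the single outcome $0$. The extension is odd, and every outcome of $\phi(x)$ has norm $|x|$. For nonzero $x$ and $x'$,
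\[
\rho(\phi(x),\phi(x'))\leq\big||x|-|x'|\big|+C_0|x'|\left|\frac{x}{|x|}-\frac{x'}{|x'|}\right|\leq(1+2C_0)|x-x'|,
\]
and the same bound is clear if either point is $0$.

Split the coordinates of $\re^k$ into $\lfloor k/4\rfloor$ blocks of four and a remainder. Apply $\phi$ to each block, on separate tensor factors, and leave the remaining coordinates unchanged. A tensor product of matrices is nonzero only if every factor is nonzero. So this defines an odd $(1+2C_0)$-Lipschitz map from $\Sigma_k$ to the measurements with outcomes in $\Sigma_{k'}$, where $k'=k-\lfloor k/4\rfloor$. Since $3\leq k'\leq6k/7$, we reach $\Sigma_3$ after $O(\log k)$ such steps. Now apply Lemma \ref{lem:compose}.
\end{proof}

For an integer $p\geq2$, the \defn{Borsuk graph} $B(k,p)$ has as vertices the points of $\Sigma_k$ with coordinates in $\frac1p\ints$. Two vertices $u$ and $v$ are adjacent if $|u+v|\leq2/p$.

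\begin{theorem}
\label{thm:four}
There is an absolute constant $C'$ such that if $k\geq4$ and $p\geq k^{C'}$, then
\[
\chi_q(B(k,p))\leq4\qquad\text{and}\qquad\chi(B(k,p))>k.
\]
Hence there is a $c>0$ such that for all large $N$, some graph on $N$ vertices has $\chi_q\leq4$ and $\chi\geq c\log N/\log\log N$.
\end{theorem}

\begin{proof}
Project the faces of a tetrahedron centred at the origin radially onto $\Sigma_3$. This covers $\Sigma_3$ by four closed sets, none of which contains an antipodal pair. By compactness, there are an $\eta>0$ and a $4$-colouring of $\Sigma_3$ in which $y$ and $y'$ have different colours whenever $|y+y'|\leq\eta$. Let $\omega$ be the map in Corollary \ref{cor:sphere}. If $u\sim v$, then
\[
\rho(\omega(u),-\omega(v))=\rho(\omega(u),\omega(-v))\leq2k^C/p,
\]
which is at most $\eta$ for a suitable $C'$. By Lemma \ref{lem:colour}, $\chi_q\leq4$.

The lower bound is the classical argument for Borsuk graphs (see \cite{mat}). Given a proper $k$-colouring, the closed $1/p$-neighbourhoods of the colour classes cover $\Sigma_k$. By the Lusternik--Schnirelmann theorem, one of these $k$ closed sets contains an antipodal pair. The corresponding class then contains $u$ and $v$ with $|u+v|\leq2/p$, a contradiction.

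With $p=\lceil k^{C'}\rceil$, the graph has at most $(2p+1)^k=\exp(O(k\log k))$ vertices. The last claim follows by choosing $k$ as large as possible and adding isolated vertices.
\end{proof}

We do not know the true rate of growth. In particular, our arguments leave open whether a graph on $N$ vertices with bounded quantum chromatic number can have chromatic number as large as a fixed power of $N$.

\begin{thebibliography}{99}

\bibitem{aus}
{\sc T.~Austin}, {\em On the failure of concentration for the $\ell^\infty$-ball}, Israel J. Math., 211 (2016), 221--238.

\bibitem{ahks}
{\sc D.~Avis, J.~Hasegawa, Y.~Kikuchi, and Y.~Sasaki}, {\em A quantum protocol to win the graph colouring game on all Hadamard graphs}, IEICE Trans. Fundamentals, E89-A (2006), 1378--1381.

\bibitem{bckt}
{\sc D.~Banakh, L.~Ciardo, M.~Kozik, and J.~Tu{\l}owiecki}, {\em Classical simulation of quantum CSP strategies}, in Proceedings of LICS, 2025.

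\bibitem{bct}
{\sc G.~Brassard, R.~Cleve, and A.~Tapp}, {\em Cost of exactly simulating quantum entanglement with classical communication}, Phys. Rev. Lett., 83 (1999), 1874--1877.

\bibitem{chrss}
{\sc A.~R. Calderbank, R.~H. Hardin, E.~M. Rains, P.~W. Shor, and N.~J.~A. Sloane}, {\em A group-theoretic framework for the construction of packings in Grassmannian spaces}, J. Algebraic Combin., 9 (1999), 129--140.

\bibitem{cmnsw}
{\sc P.~J. Cameron, A.~Montanaro, M.~W. Newman, S.~Severini, and A.~Winter}, {\em On the quantum chromatic number of a graph}, Electron. J. Combin., 14 (2007), R81.

\bibitem{cia}
{\sc L.~Ciardo}, {\em On the quantum chromatic gap}, arXiv preprint, 2025.

\bibitem{gro}
{\sc D.~Gross}, {\em Hudson's theorem for finite-dimensional quantum systems}, J. Math. Phys., 47 (2006), 122107.

\bibitem{jt}
{\sc C.~Jahel and T.~Tsankov}, {\em Invariant measures on products and on the space of linear orders}, J. \'Ec. polytech. Math., 9 (2022), 155--176.

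\bibitem{mr}
{\sc L.~Man\v{c}inska and D.~E. Roberson}, {\em Quantum homomorphisms}, J. Combin. Theory Ser. B, 118 (2016), 228--267.

\bibitem{mat}
{\sc J.~Matou\v{s}ek}, {\em Using the Borsuk--Ulam Theorem}, Springer-Verlag, Berlin, 2003.

\bibitem{mer}
{\sc N.~D. Mermin}, {\em Simple unified form for the major no-hidden-variables theorems}, Phys. Rev. Lett., 65 (1990), 3373--3376.

\bibitem{oai}
{\sc OpenAI}, {\em Hardness of finding large independent sets in three-colorable graphs}, preprint, 2026 (cited from memory).

\bibitem{per}
{\sc A.~Peres}, {\em Incompatible results of quantum measurements}, Phys. Lett. A, 151 (1990), 107--108.

\bibitem{pes}
{\sc V.~G. Pestov}, {\em On free actions, minimal flows, and a problem by Ellis}, Trans. Amer. Math. Soc., 350 (1998), 4149--4165.

\bibitem{roy}
{\sc A.~Roy}, {\em Bounds for codes and designs in complex subspaces}, J. Algebraic Combin., 31 (2010), 1--32.

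\end{thebibliography}

\end{document}
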